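# Non-proper embedded minimal disks via degenerate area functionals

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n\ge3$, $a\ge 0$ and $n+a>5+\sqrt8$, we construct complete, embedded, stable critical points of $\int x_n^a\,d\mathcal H^{n-1}$ that are not proper. In particular, for every $n\ge8$ there is a complete, embedded, non-proper minimal hypersurface of $\mathbb R^n$ that is diffeomorphic to $\mathbb R^{n-1}$. It is stable, it satisfies $|A|\le C/(1+|x|)$, and it is area-minimizing if $n\ge9$. Under this curvature bound, the dimension eight is optimal.

## 1. Introduction

Let $a\ge0$ and $\mathbb R^n_+=\{x_n\ge0\}$. The $a$-perimeter of a set $E\subset\mathbb R^n_+$ in a Borel set $V$ is
$$\mathrm{Per}_a(E;V)=\int_{\partial^*E\cap V\cap\{x_n>0\}}x_n^a\,d\mathcal H^{n-1}.$$
For integer $a$, it measures the area of rotationally symmetric hypersurfaces of $\mathbb R^{n+a}$. Gasparetto, Paiano and Velichkov [GPV] proved an $\varepsilon$-regularity theorem at the free boundary $\{x_n=0\}$. Together with a theorem of Dierkes on cones [Di], it shows that minimizers have no singularities when $n+a<5+\sqrt8$.

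Here we use that regularity theory above the threshold, and we show that properness is lost there too. Informally, our result is the following.

*If $n\ge3$ and $n+a>5+\sqrt8$, a complete, embedded, stable and contractible critical point of $\mathrm{Per}_a$ can spiral infinitely many times inside a bounded set, with bounded curvature. This happens for ordinary minimal hypersurfaces of $\mathbb R^8$.*

For $a=0$, the properness of complete embedded minimal hypersurfaces is the strong form of the embedded Calabi–Yau conjecture [Ca, Ya]. Immersed minimal disks in $\mathbb R^3$ can be complete and bounded [Na]. In contrast, Colding and Minicozzi [CM2] proved that a complete *embedded* minimal surface of finite topology in $\mathbb R^3$ is proper. The same conclusion holds if finite topology is replaced by bounded curvature [Ro, MR]. Spiralling embedded disks do exist in a ball of $\mathbb R^3$, but they are incomplete [CM1].

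In higher dimensions, Aryan and McWeeney [AM] constructed non-proper complete embedded examples in $\mathbb R^n$, $n\ge4$, by gluing infinitely many catenoids. These have infinite topology and unbounded curvature, so they satisfy the hypotheses of neither theorem above. The same paper proves a chord-arc estimate for embedded disks of bounded curvature when $4\le n\le6$, and leaves properness under a curvature bound open. Aryan, McWeeney and Tinaglia [AMT] then proved properness in $\mathbb R^4$, assuming bounded curvature and finite second Betti number.

We show that, from dimension eight on, properness fails even if one assumes trivial topology, bounded curvature and stability at once.

### 1.1. Setting of the problem

We write $\nu$ for a unit normal of a hypersurface $M$, $A$ for its second fundamental form, and $H=\operatorname{div}_M\nu$.

**Definition 1.1.** Let $M$ be a connected two-sided hypersurface immersed in $\mathbb R^n_+$, with $\partial M=M\cap\{x_n=0\}$. We call $M$ *$a$-minimal* if it meets $\{x_n=0\}$ orthogonally, its extension by reflection is smooth, and
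$$H+a\,\frac{\nu_n}{x_n}=0\qquad\text{in }\{x_n>0\}.$$
We call it *stable* if, for all $f\in C^1_c(M)$, not necessarily vanishing on $\partial M$,
$$\int_M\Big(|A|^2+a\frac{\nu_n^2}{x_n^2}\Big)f^2x_n^a\le\int_M|\nabla f|^2x_n^a .$$

Completeness refers to the intrinsic distance, with boundary points included. A sequence or a curve in $M$ is *divergent* if it eventually leaves every compact subset of $M$. We say that $M$ is *proper* if no divergent sequence is bounded in $\mathbb R^n$. *Embedded* means injectively immersed. In our examples the immersion is also a homeomorphism onto its image.

### 1.2. Main results

**Theorem 1.2 (Non-proper minimal disks).** *For every $n\ge8$ there is a complete embedded minimal hypersurface $M\subset\mathbb R^n$ with the following properties.*

1. *$M$ is stable and diffeomorphic to $\mathbb R^{n-1}$.*
2. *$|A|\le C/(1+|x|)$ on $M$.*
3. *$M$ is not proper. It contains a bounded divergent curve, and $\overline M\setminus M$ is a properly embedded minimal hypersurface diffeomorphic to $\mathbb S^1\times\mathbb R^{n-2}$.*
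4. *If $n\ge9$, every smooth compact domain of $M$ has least area among integral currents with the same boundary.*

Items (1)–(3) come from the case $a=0$ of the next theorem, by reflection.

**Theorem 1.3 (Degenerate weights).** *Let $n\ge3$, $a\ge0$ and $n+a>5+\sqrt8$. There is a complete, embedded, stable $a$-minimal hypersurface $M\subset\mathbb R^n_+$, diffeomorphic to $\mathbb R^{n-1}_+$, that satisfies $|A|\le C/(1+|x|)$ and contains a bounded divergent curve. The set $\overline M\setminus M$ is a properly embedded $a$-minimal hypersurface diffeomorphic to $\mathbb S^1\times\mathbb R^{n-2}_+$.*

The construction gives an infinite-dimensional family of such hypersurfaces; see Remark 4.4.

### 1.3. Optimality

For $3\le n\le7$, complete two-sided stable minimal hypersurfaces immersed in $\mathbb R^n$ are flat. This *stable Bernstein theorem* is due to [dCP, FS, Po] for $n=3$, [CL] for $n=4$, [CLMS] for $n=5$, [Ma] for $n=6$, and the recent preprint [HLW] for $n=7$. So Theorem 1.2 cannot hold below dimension eight. The dimension remains sharp if stability and the topological condition are both dropped.

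**Theorem 1.4.** *Let $3\le n\le7$, and let $M\subset\mathbb R^n$ be a connected, complete, embedded minimal hypersurface with bounded curvature. Then $M$ contains no bounded divergent curve. If moreover $|A|\le C/(1+|x|)$, then $M$ is proper.*

Thus complete embedded minimal hypersurfaces of $\mathbb R^n$ with $|A|\le C/(1+|x|)$ are all proper if and only if $n\le7$. The first assertion of Theorem 1.4 is a qualitative form of the chord-arc estimate in [AM]. The stable Bernstein theorem is not used in the proofs of Theorems 1.2 and 1.3.

We do not decide whether finite topology alone implies properness for $4\le n\le7$. Nor do we prove that the bound $5+\sqrt8$ is optimal for non-integer $a$.

### 1.4. Strategy of the proof

Symmetry in the last $n-2$ variables reduces the problem to $\mathrm{Per}_m$ in $\mathbb R^3_+$, where $m=n+a-3$. In cylindrical coordinates $(\rho,\theta,z)$, the cone $\{z=\sqrt m\,\rho\}$ is stationary. Its exterior is not simply connected, and we work on the universal cover, where $\theta\in\mathbb R$.

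When $m>2+\sqrt8$, the lifted cone carries positive Jacobi fields $\rho^{1-k_\mu}e^{\mu\theta}$ for all small $\mu$. We look for a minimizer that deviates from the cone like
$$\rho^{1-k_0}+\rho^{1-k_\mu}e^{\mu\theta}.$$
The second term makes the surface strictly monotone in $\theta$, so its projection to $\mathbb R^3_+$ is embedded. The first term keeps it away from the vertex, so it is complete. As $\theta\to-\infty$, it winds onto a rotationally symmetric annulus $S$. The annulus itself is known for integer $m$: it corresponds to a leaf of the Hardt–Simon foliation [HS] (see [Li] for $m=5$).

The main step is to find two ordered barriers with the above asymptotics. We then minimize between them and use [GPV] to obtain smoothness where the weight vanishes.

Several ideas are borrowed. The superposition of exponential modes follows the construction of entire solutions of the Fisher–KPP equation by Hamel and Nadirashvili [HN]. Subcalibrations are used as in [DP, DM]. The geometry was suggested by Halldorsson's rotating and shrinking solutions of curve shortening flow [Ha]; that flow is the formal limit $m\to\infty$ of our equation.

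### 1.5. Outline of the paper

Section 2 collects the facts we need about minimizers on the cover. The barriers are built in Section 3. Theorems 1.2 and 1.3 are proved in Section 4, and Theorem 1.4 in Section 5.

## 2. Preliminaries and basic properties of minimizers on the cover

In Sections 2–4 we fix $m>2+\sqrt8$. Constants depending only on $m$ are called *universal*.

### 2.1. Coordinates

Let
$$\mathcal U=\{(\rho,\theta,z):\ \rho>0,\ \theta\in\mathbb R,\ 0\le z<\sqrt m\,\rho\},$$
with the flat metric $d\rho^2+\rho^2d\theta^2+dz^2$. The map $\Pi(\rho,\theta,z)=(\rho e^{i\theta},z)$ is a local isometry into $\mathbb R^3_+$. Open and compact subsets of $\mathcal U$ may meet $\{z=0\}$. We write $x=\rho\partial_\rho+z\partial_z$ for the position field, and we set
$$t=-\log\rho\in\mathbb R,\qquad \zeta=1-\frac{z^2}{m\rho^2}\in(0,1].$$
The map $T_{\tau,\alpha}(t,\theta,\zeta)=(t+\tau,\theta+\alpha,\zeta)$ is a dilation composed with a rotation, so it multiplies $\mathrm{Per}_m$ by a constant.

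All sets have locally finite $m$-perimeter and are identified up to null sets. We denote by $\partial E$ the closure of $\partial^*E\cap\{z>0\}$, and by $\nu$ the outer normal. We call $E$ *star-shaped* if $T_{\tau,0}E\subset E$ for all $\tau\ge0$.

### 2.2. Subminimizers and superminimizers

**Definition 2.1.** A set $E$ is a *minimizer* in an open set $V$ if $\mathrm{Per}_m(E;V')\le\mathrm{Per}_m(F;V')$ whenever $V'$ is open and $E\triangle F\Subset V'\Subset V$. It is a *subminimizer* if this holds for all such $F\subset E$, and a *superminimizer* if it holds for all such $F\supset E$. If $V$ is not specified, then $V=\mathcal U$.

In every open set we have
$$\mathrm{Per}_m(E\cap F)+\mathrm{Per}_m(E\cup F)\le\mathrm{Per}_m(E)+\mathrm{Per}_m(F).\tag{2.1}$$
Hence a set that is both a subminimizer and a superminimizer is a minimizer.

**Lemma 2.2.** *Let $h\in C^\infty(\mathbb R\times(0,1])$ and $E=\{t>h(\theta,\zeta)\}$. If $H+m\nu_z/z\ge0$ on $\partial E\cap\{z>0\}$, then $E$ is a superminimizer. If the opposite inequality holds, then $E$ is a subminimizer.*

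**Proof.** Since $x\cdot\nabla(h-t)=1$, the field $Y=\nabla(h-t)/|\nabla(h-t)|$ is smooth on $\mathcal U$. It equals $\nu$ on $\partial E$. The level sets of $h-t$ are the dilations of $\partial E$, so in the first case $\operatorname{div}(z^mY)\ge0$ everywhere. Let $F\supset E$ with $F\setminus E\Subset V'$. The weight vanishes on $\{z=0\}$, so the divergence theorem gives
$$0\le\int_{F\setminus E}\operatorname{div}(z^mY)=\int_{\partial^*F\cap V'}z^m\,Y\cdot\nu_F-\mathrm{Per}_m(E;V')\le\mathrm{Per}_m(F;V')-\mathrm{Per}_m(E;V').$$
The second case is symmetric. ∎

### 2.3. Regularity

We use the following known results for minimizers in $\mathbb R^3_+$ or in $\mathcal U$.

- **(R1) Compactness** [GPV, Section 2]. Sets with locally uniformly bounded $m$-perimeter are precompact in $L^1_{loc}$, and $\mathrm{Per}_m$ is lower semicontinuous. If $E_j$ are minimizers in open sets increasing to $V$, a subsequence converges to a minimizer $E$ in $V$, and $\partial E_j\to\partial E$ locally in the Hausdorff sense. (The usual cut-and-paste proof of minimality of the limit works in any relatively compact open set.)
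- **(R2) Blow-ups** [GPV, Section 3.1]. At every point of $\partial E\cap\{z=0\}$, a minimizer $E$ has a blow-up $K\subset\mathbb R^3_+$ that is a minimizing cone with $0\in\partial K$.
- **(R3) $\varepsilon$-regularity** [GPV, Theorem 1.3]. There are universal $\varepsilon_0,\gamma,C>0$ as follows. Let $E\subset B_1^+$ be a minimizer in $B_1^+$ with $\{x_1<-\varepsilon\}\cap B_1^+\subset E\subset\{x_1<\varepsilon\}$, where $\varepsilon\le\varepsilon_0$. Then $\partial E\cap B_{1/2}^+$ is a graph $x_1=u(x_2,z)$ with $\|u\|_{C^{1,\gamma}}\le C\varepsilon$.
- **(R4) Schauder estimates** [TTV, Theorem 1.1]. Let $u$ be a weak solution of $\operatorname{div}(z^mc\,\nabla u)=0$ in a half-disk, with the natural boundary condition on $\{z=0\}$. If $c\in C^{k,\gamma}$ and $\inf c>0$, then $u\in C^{k+1,\gamma}$ in smaller closed half-disks, with the corresponding estimate.
- **(R5) Interior regularity** [Si, Chapter 7]. In $\{z>0\}$, the boundary of a minimizer is an area-minimizing surface for the metric $z^m|dx|^2$ on a three-manifold. So it is smooth there, and so is the convergence in (R1).

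Minimizers may be singular on $\{z=0\}$ when $m$ is large. Star-shaped ones are not.

**Proposition 2.3.** *If $E$ is a star-shaped minimizer, then the components of $\partial E$ are $m$-minimal surfaces. If star-shaped minimizers converge in $L^1_{loc}(\mathcal U)$, their boundaries converge locally smoothly, up to $\{z=0\}$.*

**Proof. Step 1: blow-ups.** Let $p\in\partial E\cap\{z=0\}$ and let $K$ be given by (R2). Under the blow-up, dilations about the origin become translations along the horizontal vector $e=\partial_\rho(p)$. Hence $K-\lambda e\subset K$ for $\lambda>0$, and $\nu\cdot e\ge0$ on the smooth surface $\partial K\cap\{z>0\}$.

The link of this surface is a nonempty, properly embedded one-dimensional submanifold of the open hemisphere. Parametrize one component by arclength as $\omega$. The radial principal curvature vanishes, so $\nu'=H\omega'$. Thus $\nu_z'=-m\nu_z z'/z$, and $z^m\nu_z$ is constant along $\omega$.

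Suppose this constant is not zero. Then $z$ is bounded below on $\omega$, so $\omega$ is a closed curve. The cone over $\omega$ cuts $\{z=1\}$ in a closed curve whose unit normal $N$ satisfies $N\cdot e\ge0$. Since $\oint N=0$, we get $N\cdot e\equiv0$, which is impossible for a closed curve.

Therefore $\nu_z=H=0$, and every component of the link is a half great circle through the pole. Distinct components are disjoint, so there is only one. Hence $\partial K$ is a vertical half-plane.

**Step 2: smoothness.** By (R1) and (R3), near $p$ the set $\partial E$ is the graph of a $C^{1,\gamma}$ function $u(\ell,z)$, where $\ell$ is a horizontal linear coordinate. Iterating (R4) with $c=(1+|\nabla u|^2)^{-1/2}$ gives $u\in C^\infty$ up to $\{z=0\}$. The equation reads
$$(1+u_z^2)u_{\ell\ell}-2u_\ell u_zu_{\ell z}+(1+u_\ell^2)u_{zz}+m(1+|\nabla u|^2)\frac{u_z}{z}=0.$$
It forces $u_z(\ell,0)=0$. Suppose $c_j(\ell)z^j$, with $j\ge3$, were the first nonzero odd term in the Taylor expansion of $u$ in $z$. The coefficient of $z^{j-2}$ in the equation would then be $j(j-1+m)(1+u_\ell^2)c_j\not\equiv0$. So all odd terms vanish, and the even extension of $u$ is smooth.

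**Step 3: convergence.** A limit $E$ of star-shaped minimizers $E_j$ is a star-shaped minimizer, so it is smooth. Around each point of $\partial E\cap\{z=0\}$ there is therefore a small ball in which (R3) applies to all $E_j$ with $j$ large. Then (R4) gives uniform bounds on all derivatives. At the remaining points we use (R5). ∎

### 2.4. Jacobi fields

On an $m$-minimal surface $\Sigma$, let $\Delta_m=z^{-m}\operatorname{div}_\Sigma(z^m\nabla\,\cdot)$. Dilations and rotations preserve $m$-minimality. So the functions $x\cdot\nu$ and $\partial_\theta\cdot\nu$ solve the Jacobi equation
$$\Delta_m\varphi+\big(|A|^2+m\nu_z^2/z^2\big)\varphi=0.\tag{2.2}$$
Both extend to smooth even functions on the reflected surface.

**Lemma 2.4.** *A smooth even solution $\varphi\ge0$ of (2.2) is either identically zero or positive on all of $\Sigma$, boundary included.*

**Proof.** If $\varphi\not\equiv0$, the strong maximum principle gives $\varphi>0$ in $\{z>0\}$. Suppose $\varphi(p)=0$ with $p\in\partial\Sigma$, and use graph coordinates $(\ell,z)$ centered at $p$. By $m$-minimality, $\Delta_m\ell=0$ and $\Delta_mz=m/z$. Hence $\Delta_m(z-\ell^2)\ge m/z-2>0$ on $D=\{\ell^2<z<\varepsilon\}$, if $\varepsilon$ is small.

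For small $c>0$ we have $\varphi\ge c(z-\ell^2)$ on $\partial D$. Since $\Delta_m\varphi\le0$, the same holds in $D$. Thus $\varphi(0,z)\ge cz$, which is impossible for a smooth even function vanishing at $p$. ∎

## 3. Barriers

### 3.1. The equation for graphs over the cone

**Lemma 3.1.** *Let $g(t,\theta)$ be smooth, and set $y=\frac12g_t-g$ and $q=\frac12g_\theta$. On the boundary of $\{\zeta<g\}$ in $\{z>0\}$, the quantity $H+m\nu_z/z$ is a positive multiple of*
$$\begin{aligned}\mathcal P[g]={}&(1-g)(1+2y-y_t-q_\theta)+(1+y)^2(my-1-mq_\theta)\\&+2m(1+y)\,q\,(q_t-q)+q^2(my-my_t-1).\end{aligned}$$

**Proof.** The set is $\{\Phi<0\}$, where $\Phi=w-z^2/(2m)$ and $w=\frac12\rho^2(1-g)$. We have
$$|\nabla\Phi|^3\Big(H+m\frac{\nu_z}z\Big)=|\nabla\Phi|^2\Big(\Delta\Phi+m\frac{\Phi_z}z\Big)-\nabla^2\Phi(\nabla\Phi,\nabla\Phi).$$
On the boundary, $z^2=2mw$. So $m$ times the right-hand side equals
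$$2w(\Delta w-1)+m\big(|\nabla w|^2\Delta w-\nabla^2w(\nabla w,\nabla w)\big)-(m+1)|\nabla w|^2 .$$
In the orthonormal polar frame,
$$\nabla w=\rho\,(1+y,\,-q),\qquad \nabla^2w=\begin{pmatrix}1+y-y_t&q_t-q\\ q_t-q&1+y-q_\theta\end{pmatrix}.$$
Substituting gives $\rho^2\mathcal P[g]$. ∎

We write $\mathcal P=\mathcal L+\mathcal R$, where
$$\mathcal L[g]=-\tfrac12\big(g_{tt}-(m+2)g_t+2(m+1)g+(m+1)g_{\theta\theta}\big).$$
The remainder $\mathcal R$ is a polynomial in the 2-jet of $g$, with universal coefficients and only quadratic and cubic terms.

The function $e^{kt+\mu\theta}$ lies in the kernel of $\mathcal L$ exactly when
$$k^2-(m+2)k+(m+1)(2+\mu^2)=0.\tag{3.1}$$
For $\mu=0$ the discriminant is $d^2$, where
$$d=\sqrt{(m-2)^2-8}>0.$$
This is where the assumption $m>2+\sqrt8$ enters. For small $\mu\ge0$, let $k_\mu$ be the smaller root of (3.1). It is smooth and strictly increasing in $\mu$. We have $k_0=2(1+b)$, where $b=(m-2-d)/4\in(0,1)$. Moreover, for every $\beta$,
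$$2\beta^2-(m-2)\beta+1=(b-\beta)\big(d+2(b-\beta)\big).\tag{3.2}$$

### 3.2. Two rotationally symmetric profiles

Set
$$\delta=\min\{1,d/8\},\qquad\kappa=\frac{2(3m+2)}d,\qquad\Lambda(g)=g\Big(1+\frac{\kappa\,g^\delta}{1+b}\Big)^{b/\delta}.$$
The function $\Lambda$ is an increasing bijection of $[0,\infty)$, and $\Lambda(g)\ge g$. Let $\Gamma=\Lambda^{-1}$.

**Lemma 3.2.** *There is a universal $c>0$ such that, for $\bar s=\lambda e^{k_0t}$ with $\lambda>0$,*
$$\mathcal P[\bar s]\ge c\,\bar s^{\,2}\quad\text{where }\bar s\le1,\qquad\quad\mathcal P[\Gamma(\bar s)]\le-c\,\bar s^{\,1+\delta}\quad\text{where }\bar s\le\Lambda(1).$$

**Proof.** Suppose that $g=g(t)>0$ solves $g_t=2g(1+\beta(g))$ for some function $\beta$. Then $q=0$, $y=g\beta$ and $y_t=2g(1+\beta)(\beta+g\beta')$. Expanding, we find
$$\frac{\mathcal P[g]}g=-\big(2\beta^2-(m-2)\beta+1\big)+(2m+1)g\beta^2+mg^2\beta^3-2(1-g)(1+\beta)g\beta'.\tag{3.3}$$

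For $g=\bar s$ we have $\beta\equiv b$. By (3.2), $\mathcal P[g]\ge(2m+1)b^2g^2$.

For $g=\Gamma(\bar s)$ we have $\beta(g)=b/(1+\kappa g^\delta)$, because this function satisfies $g\Lambda'/\Lambda=(1+b)/(1+\beta)$. Note that
$$0<\beta<1,\qquad b-\beta=\kappa g^\delta\beta,\qquad0\le-g\beta'\le\delta(b-\beta).$$
For $g\le1$, formulas (3.2) and (3.3) give
$$\frac{\mathcal P[g]}g\le-(d-4\delta)(b-\beta)+(3m+1)g\beta\le\Big(-\frac{d\kappa}2+3m+1\Big)g^\delta\beta=-g^\delta\beta .$$
We conclude because $\beta\ge b/(1+\kappa)$ and $g\ge\bar s/\Lambda(1)$. ∎

### 3.3. Superposition of modes

Let $\mu_0>0$ be small, and let $\sigma\ne0$ be a finite nonnegative measure on $[0,\mu_0]$. Define
$$s(t,\theta)=\int e^{k_\mu t+\mu\theta}\,d\sigma(\mu),\qquad E_-=\{\Lambda(\zeta)<s\},\qquad E_+=\{\zeta<s\}.\tag{3.4}$$
Then $\mathcal L[s]=0$ and $E_-\subset E_+$. Since $s_t\ge k_0s$, the map $t\mapsto s(t,\theta)$ is an increasing diffeomorphism from $\mathbb R$ onto $(0,\infty)$. Hence $E_\pm=\{t>h_\pm(\theta,\zeta)\}$ for smooth functions $h_+\le h_-$.

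**Proposition 3.3.** *There is a universal $\mu_0>0$ such that, for every $\sigma$ as above, $E_+$ is a superminimizer and $E_-$ is a subminimizer.*

**Proof.** By Lemmas 2.2 and 3.1, it suffices to show that $\mathcal P[s]\ge0$ where $s\le1$, and that $\mathcal P[\Gamma(s)]\le0$ where $s\le\Lambda(1)$.

Fix a point where $s\le\Lambda(1)$. Let $\bar s=\lambda e^{k_0t}$ agree with $s$ at that point. All the estimates below are at that point, with universal constants. Differentiating under the integral, we get
$$|s_t-k_0s|+|s_{tt}-k_0^2s|+|s_\theta|+|s_{t\theta}|+|s_{\theta\theta}|\le C\mu_0s.\tag{3.5}$$
So the 2-jets of $s$ and $\bar s$ are $O(s)$ and differ by $O(\mu_0s)$. As $\mathcal L[s]=\mathcal L[\bar s]=0$, Lemma 3.2 gives
$$\mathcal P[s]\ge\mathcal P[\bar s]-C\mu_0s^2\ge(c-C\mu_0)s^2.$$

For the other barrier, let $D=s\frac d{ds}$. With $\beta$ evaluated at $\Gamma$, we have
$$D\Gamma=\Gamma\,\frac{1+\beta}{1+b},\qquad D^2\Gamma=D\Gamma\,\frac{1+\beta+\Gamma\beta'}{1+b}.$$
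It follows that $|D^j(\Gamma(s)-s)|\le Cs^{1+\delta}$ for $j=0,1,2$. By (3.5), the first and second derivatives of $\log s$ and $\log\bar s$ are bounded and differ by $O(\mu_0)$. The chain rule then shows that:

- the 2-jets of $\Gamma(s)-s$ and $\Gamma(\bar s)-\bar s$ differ by $O(\mu_0s^{1+\delta})$;
- the 2-jets of $\Gamma(s)$ and $\Gamma(\bar s)$ are $O(s)$ and differ by $O(\mu_0s)$.

Now $\mathcal P[\Gamma(s)]=\mathcal L[\Gamma(s)-s]+\mathcal R[\Gamma(s)]$, and the same identity holds for $\bar s$. Therefore
$$\mathcal P[\Gamma(s)]\le\mathcal P[\Gamma(\bar s)]+C\mu_0(s^{1+\delta}+s^2)\le-(c-C\mu_0)s^{1+\delta}.$$
Both required inequalities hold once $\mu_0$ is small. ∎

We fix such a $\mu_0$, small enough that also $k_{\mu_0}<(1+\delta)k_0$.

## 4. Construction of the spirals

### 4.1. A minimizer between the barriers

**Proposition 4.1.** *There is a unique minimizer $E\supset E_-$ that is contained in every superminimizer containing $E_-$. It satisfies $E\subset E_+$ and*
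$$T_{\tau,\alpha}E\subset E\qquad\text{for all }\tau,\alpha\ge0.\tag{4.1}$$

**Proof.** Take open sets $V_j\Subset V_j'\Subset V_{j+1}$ exhausting $\mathcal U$. For fixed $j$, write $P=\mathrm{Per}_m(\,\cdot\,;V_j')$. By (R1), $P$ attains its minimum among the sets $F$ with $E_-\subset F\subset E_-\cup V_j$. Among the sets attaining it, we can choose one, $E_j$, with least volume in $V_j$.

By construction, $E_j$ is a superminimizer in $V_j$. Let $F\subset E_j$ with $E_j\setminus F\Subset V_j$. Since $E_-$ is a subminimizer, (2.1) gives
$$P(E_j)\le P(F\cup E_-)\le P(F)+P(E_-)-P(F\cap E_-)\le P(F).$$
So $E_j$ is a minimizer in $V_j$.

Let $G\supset E_-$ be a superminimizer. Then $P(G)\le P(G\cup E_j)$, and (2.1) gives $P(E_j\cap G)\le P(E_j)$. The set $E_j\cap G$ is admissible, so the choice of $E_j$ forces $E_j\subset G$.

By (R1), a subsequence of $E_j$ converges to a minimizer $E$ with the stated property. That property implies uniqueness and $E\subset E_+$.

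Finally, let $T=T_{\tau,\alpha}$ with $\tau,\alpha\ge0$. As $s$ is nondecreasing in both variables, $TE_-\subset E_-$. So $T^{-1}E$ is a minimizer containing $E_-$, and hence $E\subset T^{-1}E$. ∎

**Lemma 4.2.** *Let $E$ be any star-shaped minimizer with $E_-\subset E\subset E_+$. Then $x\cdot\nu>0$ on $\partial E$, and $E=\{t>h(\theta,\zeta)\}$ for some $h\in C^\infty(\mathbb R\times(0,1])$ with $h_+\le h\le h_-$.*

**Proof.** By Proposition 2.3, $\partial E$ is smooth, and star-shapedness gives $x\cdot\nu\ge0$. A component on which $x\cdot\nu\equiv0$ would contain a whole ray, contradicting $\partial E\subset\{h_+\le t\le h_-\}$. So $x\cdot\nu>0$ by Lemma 2.4.

Every ray therefore crosses $\partial E$ exactly once, transversally. This defines $h$ as a smooth function of $(\theta,z/\rho)$, even in the second variable. A smooth even function is a smooth function of the square [Wh], so $h$ is smooth in $(\theta,\zeta)$. ∎

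### 4.2. Projection to the half-space

From now on, $\sigma$ is the unit Dirac mass at $0$ plus a probability measure on $(0,\mu_0]$. The simplest choice gives $s=e^{k_0t}+e^{k_{\mu_0}t+\mu_0\theta}$. Let $E=\{t>h\}$ be given by Proposition 4.1 and Lemma 4.2, and set $\Sigma=\Pi(\partial E)$.

**Proposition 4.3.** *The $m$-minimal surface $\Sigma$ is embedded and complete, and it satisfies $|A|\le C/(1+|x|)$. The set $S=\overline\Sigma\setminus\Sigma$ is a properly embedded, rotationally symmetric $m$-minimal annulus.*

**Proof. Step 1: strict monotonicity.** By (4.1), $h_\theta\le0$. As $\theta\to+\infty$ we have $s\to\infty$, so $h\le h_-\to-\infty$. Hence $h_\theta\not\equiv0$. Lemma 2.4, applied to $-\partial_\theta\cdot\nu$, gives $h_\theta<0$ everywhere.

**Step 2: the limit annulus.** As $\alpha\to+\infty$, the sets $T_{0,\alpha}E=\{t>h(\theta-\alpha,\zeta)\}$ decrease to a rotationally invariant, star-shaped minimizer $E_0$. Since $s(t,\theta-\alpha)\to e^{k_0t}$, the set $E_0$ lies between the barriers of the Dirac mass at $0$. By Lemma 4.2, $E_0=\{t>h_0(\zeta)\}$, where $h_0$ is smooth and
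$$\log\zeta\le k_0h_0(\zeta)\le\log\Lambda(\zeta).\tag{4.2}$$
By Proposition 2.3, $T_{0,\alpha}\partial E\to\partial E_0$ locally smoothly. In particular, $h(\theta,\zeta)\uparrow h_0(\zeta)$ as $\theta\to-\infty$. Put
$$S=\Pi(\{t=h_0\}),\qquad\Omega=\Pi(\{t<h_0\}).$$
By (4.2), on $\Omega\cup S$ we have $\rho\ge\rho_0:=\Lambda(1)^{-1/k_0}$, and $\rho\to\infty$ as $\zeta\to0$. Thus $S$ is properly embedded and $\overline\Omega=\Omega\cup S$.

**Step 3: embeddedness.** For each $\zeta$, the map $\theta\mapsto h(\theta,\zeta)$ is a decreasing diffeomorphism from $\mathbb R$ onto $(-\infty,h_0(\zeta))$. Let $\Theta(t,\zeta)$ be its inverse. It is smooth, and
$$\Sigma=\{(\rho e^{i\theta},z)\in\Omega:\ e^{i\theta}=e^{i\Theta(t,\zeta)}\}.\tag{4.3}$$
So $\Sigma$ is an embedded surface, closed in $\Omega$, and its rotations foliate $\Omega$. Since $h(\theta,\zeta)<h_0(\zeta)$ for every finite $\theta$, we have $\Theta\to-\infty$ at the points of $S$.

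The point of $S$ with coordinates $(\theta,\zeta)$ is the limit, as $j\to\infty$, of the points of $\Sigma$ with parameters $(\theta-2\pi j,\zeta)$. Hence $\overline\Sigma\setminus\Sigma=S$.

**Step 4: completeness.** On $\partial E$ we have $|\nabla\theta|\le1/\rho_0$. An intrinsic Cauchy sequence in $\Sigma$ therefore converges to a point of $\overline\Omega$, with $\Theta$ bounded along the sequence. The limit cannot lie on $S$, so it lies on $\Sigma$.

**Step 5: curvature.** In $\{z>0\}$, the surface $\Sigma$ is two-sided, minimal and stable for the metric $z^m|dx|^2$, because $E$ is a minimizer. Schoen's estimate [Sc] bounds the curvature of such a surface at the center of a compact intrinsic ball, in terms of the radius and the ambient geometry. Given $p\in\Sigma$ with $z(p)>0$, dilate so that $z(p)=1$. By Step 4, the closed intrinsic ball of Euclidean radius $1/2$ about $p$ is compact, and it lies in $\{1/2\le z\le3/2\}$. Scaling back, we get $|A|\le C/z$. In particular, $|A|\le C/\rho$ where $z\ge\rho$.

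Suppose that $\rho|A|\to\infty$ along points $p_j\in\partial E$ with $z\le\rho$. Choose maps $T_j=T_{\tau_j,\alpha_j}$ that send $p_j$ into the compact set $\{\rho=1,\ \theta=0,\ z\le1\}\subset\mathcal U$. By (R1) and Proposition 2.3, a subsequence of $T_j\partial E$ converges smoothly near this set, a contradiction.

Hence $|A|\le C/\rho$ everywhere. We conclude because $\rho\ge\rho_0$ and $|x|\le\sqrt{1+m}\,\rho$ on $\Sigma$. By Step 2, the same bound holds on $S$. ∎

### 4.3. Proofs of the existence theorems

**Proof of Theorem 1.3.** Take $m=n+a-3$, write $\mathbb R^n=\mathbb C\times\mathbb R^{n-2}$, and define
$$\widehat\Sigma=\{(x',\xi):\ (x',|\xi|)\in\Sigma\}.$$
Define $\widehat S$ and $\widehat\Omega$ in the same way. Since $\zeta=1-|\xi|^2/(m|x'|^2)$ is smooth for $x'\ne0$, formula (4.3) shows that $\widehat\Sigma$ is a smooth embedded hypersurface. It is parametrized diffeomorphically by
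$$\mathbb R\times B^{n-2}_{\sqrt m}\ni(\theta,\eta)\longmapsto e^{-h(\theta,\,1-|\eta|^2/m)}\,(e^{i\theta},\eta).\tag{4.4}$$
Replacing $h$ by $h_0$ shows that $\widehat S\cong\mathbb S^1\times\mathbb R^{n-2}$. Steps 3 and 4 above apply unchanged, so $\widehat\Sigma$ is complete and its closure is $\widehat\Sigma\cup\widehat S$. The curve $\{\eta=0,\ \theta\le0\}$ is divergent and bounded.

The principal curvatures of $\widehat\Sigma$ are those of $\Sigma$, together with $\nu_z/z=-H_\Sigma/m$, repeated $n-3$ times. This gives the curvature bound. Moreover $\nu_n/x_n=\nu_z/z$, so
$$H_{\widehat\Sigma}+a\frac{\nu_n}{x_n}=H_\Sigma+(n-3+a)\frac{\nu_z}z=0.$$
Hence $M=\widehat\Sigma\cap\mathbb R^n_+$ is $a$-minimal, and so is $\widehat S\cap\mathbb R^n_+$.

Finally, $\varphi=x\cdot\nu$ is a positive solution of the Jacobi equation on $M$, even in $x_n$. Multiplying that equation by $x_n^af^2/\varphi$ and integrating by parts, we obtain
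$$\int_M\Big(|A|^2+a\frac{\nu_n^2}{x_n^2}\Big)f^2x_n^a=\int_M\Big(|\nabla f|^2-|\nabla f-f\nabla\log\varphi|^2\Big)x_n^a .$$
So $M$ is stable. ∎

**Proof of Theorem 1.2.** Take $a=0$ and $m=n-3\ge5$, and let $M=\widehat\Sigma$. The previous proof gives (1)–(3). Stability holds for all variations, since $x\cdot\nu$ is a positive Jacobi field on the whole of $M$.

To prove (4), let $n\ge9$. The cone $\mathbf C=\{|\xi|=\sqrt m\,|x'|\}$ is then area-minimizing [La]. By [HS, Theorem 2.1], the region $\{|\xi|>\sqrt m\,|x'|\}$ is foliated by the dilations of a smooth minimal hypersurface. As the dilation factor tends to $0$, these leaves converge smoothly to $\mathbf C$ away from the origin, with multiplicity one.

We define a unit vector field $Y$ on $\mathbb R^n\setminus\{0\}$ as follows.

- In $\widehat\Omega$, it is the normal to the rotations of $M$, with $x\cdot Y>0$.
- In $\{\zeta>0,\ t\ge h_0(\zeta)\}$, it is the normal $\nabla(h_0-t)/|\nabla(h_0-t)|$ to the dilations $\lambda\widehat S$, $0<\lambda\le1$.
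- On $\mathbf C\setminus\{0\}$, it is $\nabla\zeta/|\nabla\zeta|$.
- In $\{|\xi|>\sqrt m\,|x'|\}$, it is the normal to the Hardt–Simon leaves that continuously extends the value on $\mathbf C$.

The field $Y$ is continuous across $\widehat S$, because $\Theta\to-\infty$ there and $T_{0,\alpha}\partial E\to\partial E_0$ smoothly.

It is also continuous across $\mathbf C\setminus\{0\}$. Indeed, in $\{1/2\le\rho\le2\}$ the surfaces $\lambda S$ have uniformly bounded curvature, and by (4.2) they lie in $\{0<\zeta\le C\lambda^{k_0}\}$. So their tangent planes approach those of the cone as $\lambda\to0$. This means that $|h_0'(\zeta)|\to\infty$ as $\zeta\to0$. Since $h_0\to-\infty$, we must have $h_0'\to+\infty$, and the orientations agree.

Away from $\mathbf C\cup\widehat S$, the field $Y$ is the unit normal of a smooth minimal foliation, so $\operatorname{div}Y=0$ there. Being continuous off the origin and bounded, $Y$ is divergence-free in $\mathbb R^n$ in the sense of distributions.

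Its mollifications $Y_\varepsilon$ are divergence-free, satisfy $|Y_\varepsilon|\le1$, and converge to $\nu$ uniformly on every compact domain $M'\subset M$. Let $Q$ be an integral current with the same boundary as $M'$. The fluxes of $Y_\varepsilon$ through $M'$ and $Q$ agree, so
$$\mathcal H^{n-1}(M')=\lim_{\varepsilon\to0}\int_{M'}Y_\varepsilon\cdot\nu\le\mathbf M(Q).\qquad∎$$

**Remark 4.4 (An infinite-dimensional family).** Different probability measures on $(0,\mu_0]$ give surfaces that are not rotations of one another about the $z$-axis.

To see this, suppose first that two measures $\sigma,\sigma'$ give the same minimizer $E$. On $\partial E$, both $s$ and $s'$ lie in $[\zeta,\Lambda(\zeta)]$, so $|s-s'|\le Cs^{1+\delta}$ there. Since $k_{\mu_0}<(1+\delta)k_0$, restricting to $\theta=0$ shows that
$$f(t)=\int e^{(k_\mu-k_{\mu_0})t}\,d(\sigma-\sigma')(\mu)\longrightarrow0\qquad\text{as }t\to-\infty.$$
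The function $f$ is entire, of exponential type, and bounded on $\{\operatorname{Re}t\ge0\}$. The Phragmén–Lindelöf principle in the two left quadrants and Liouville's theorem give $f\equiv0$. As $\mu\mapsto k_\mu$ is injective, $\sigma=\sigma'$.

Finally, $T_{0,\alpha}E$ is the minimizer associated with $e^{-\mu\alpha}\sigma$. This measure has total mass $2$ only when $\alpha=0$.

## 5. Properness in dimensions at most seven

In this section $M$ is as in Theorem 1.4, and $\mathcal B_R(p)$ denotes an intrinsic ball. The next lemma is the classical limit-leaf argument of [MR]; see also [AM].

**Lemma 5.1.** *Let $p_j$ be a divergent sequence in $M$ that converges in $\mathbb R^n$. Along a subsequence, $\sup_{\mathcal B_R(p_j)}|A|\to0$ for every $R>0$.*

**Proof.** After passing to a subsequence, the balls $\mathcal B_j(p_j)$ are pairwise disjoint. By the curvature bound, we may also assume that the pointed immersions $(M,p_j)$ converge smoothly to a complete minimal immersion. Let $N$ be its universal cover, which is two-sided.

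Over any compact subset of $N$, and for large $j$, the ball $\mathcal B_j(p_j)$ contains the normal graph of a function $u_j$, where $u_j\to0$ smoothly. Since $M$ is embedded, $u_j-u_{j+1}$ does not vanish. This difference solves a linear elliptic equation whose coefficients converge to those of the Jacobi operator of $N$. Dividing by its value at the base point and using the Harnack inequality, we obtain a positive Jacobi field on $N$ in the limit. So $N$ is stable, and it is flat by the stable Bernstein theorem. ∎

**Proof of Theorem 1.4. Step 1: bounded curves.** Suppose a divergent curve lies in a Euclidean ball of radius $R$. Apply Lemma 5.1 to a divergent sequence $p_j$ on it. For large $j$, geodesics of length $3R$ from $p_j$ are nearly straight. So $\partial\mathcal B_{3R}(p_j)$ is at Euclidean distance greater than $2R$ from $p_j$. The curve must reach $\partial\mathcal B_{3R}(p_j)$, a contradiction.

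**Step 2: a half-space.** Assume now that $|A|\le C/(1+|x|)$ and that $M$ is not proper. After a rigid motion, Lemma 5.1 gives a divergent sequence $p_j\to0$ near which $M$ converges to $\{x_n=0\}$. More precisely, for every $R$ and all large $j$, the ball $\mathcal B_{2R}(p_j)$ contains the graph through $p_j$ of a function $f_j$ on the disk $D_R\subset\mathbb R^{n-1}$, and $f_j\to0$ smoothly.

A path in $M$ from $\{x_n<0\}$ to $\{x_n>0\}$ would meet these graphs for all large $j$, once $R$ is large. This is impossible, because $M$ is embedded and $p_j$ diverges. So we may assume $x_n\ge0$ on $M$. Since $M$ is not a hyperplane, $x_n$ is a positive harmonic function on $M$.

The Gauss equation gives $\operatorname{Ric}\ge-|A|^2$. Applying the Cheng–Yau gradient estimate [CY] on intrinsic balls of radius $(1+|x|)/2$, we get
$$|\nabla_M\log x_n|\le\frac C{1+|x|}.\tag{5.1}$$

**Step 3: an entire graph.** Let $R_j$ be the supremum of the radii $R$ such that $f_j$ extends to $D_R$ with $|\nabla f_j|\le1$ and with graph in $M$. Suppose $R_j<\infty$. The minimal surface equation is uniformly elliptic for $f_j$, so the Harnack inequality gives $f_j\le Cf_j(0)$ on $D_{R_j/2}$. Integrating (5.1) along radial segments extends this bound to $D_{R_j}$, with $C$ independent of $j$.

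By (5.1) again, $|\nabla_Mx_n|\le Cf_j(0)\le1/2$ on the graph if $j$ is large. This means $|\nabla f_j|\le1/\sqrt3$. By completeness and the curvature bound, $f_j$ extends to a larger disk with $|\nabla f_j|\le1$, a contradiction.

So $R_j=\infty$ for large $j$. Then $f_j$ is a positive entire solution of a uniformly elliptic equation in divergence form, and it is constant. Hence $M$ is a hyperplane, which contradicts the assumption that it is not proper. ∎

## References

[AM] S. Aryan, A. D. McWeeney, *On the Calabi–Yau conjectures for minimal hypersurfaces in higher dimensions*, arXiv:2602.16048.

[AMT] S. Aryan, A. D. McWeeney, G. Tinaglia, *Calabi–Yau conjecture for minimal hypersurfaces in $\mathbb R^4$ with bounded geometry*, arXiv:2608.04364.

[Ca] E. Calabi, *Problems in differential geometry*, Proc. U.S.–Japan Seminar in Differential Geometry (Kyoto, 1965), 1966.

[CY] S.-Y. Cheng, S.-T. Yau, *Differential equations on Riemannian manifolds and their geometric applications*, Comm. Pure Appl. Math. 28 (1975).

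[CL] O. Chodosh, C. Li, *Stable minimal hypersurfaces in $\mathbb R^4$*, Acta Math. 233 (2024).

[CLMS] O. Chodosh, C. Li, P. Minter, D. Stryker, *Stable minimal hypersurfaces in $\mathbb R^5$*, arXiv:2401.01492.

[CM1] T. H. Colding, W. P. Minicozzi II, *Embedded minimal disks: proper versus nonproper—global versus local*, Trans. Amer. Math. Soc. 356 (2004).

[CM2] T. H. Colding, W. P. Minicozzi II, *The Calabi–Yau conjectures for embedded surfaces*, Ann. of Math. 167 (2008).

[DM] G. De Philippis, F. Maggi, *Sharp stability inequalities for the Plateau problem*, J. Differential Geom. 96 (2014).

[DP] G. De Philippis, E. Paolini, *A short proof of the minimality of Simons cone*, Rend. Semin. Mat. Univ. Padova 121 (2009).

[Di] U. Dierkes, *On the non-existence of energy stable minimal cones*, Ann. Inst. H. Poincaré Anal. Non Linéaire 7 (1990).

[dCP] M. do Carmo, C. K. Peng, *Stable complete minimal surfaces in $\mathbb R^3$ are planes*, Bull. Amer. Math. Soc. 1 (1979).

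[FS] D. Fischer-Colbrie, R. Schoen, *The structure of complete stable minimal surfaces in 3-manifolds of nonnegative scalar curvature*, Comm. Pure Appl. Math. 33 (1980).

[GPV] C. Gasparetto, F. Paiano, B. Velichkov, *Regularity for free boundary surfaces minimizing degenerate area functionals*, arXiv preprint, 2025.

[Ha] H. P. Halldorsson, *Self-similar solutions to the curve shortening flow*, Trans. Amer. Math. Soc. 364 (2012).

[HN] F. Hamel, N. Nadirashvili, *Travelling fronts and entire solutions of the Fisher–KPP equation in $\mathbb R^N$*, Arch. Ration. Mech. Anal. 157 (2001).

[HS] R. Hardt, L. Simon, *Area minimizing hypersurfaces with isolated singularities*, J. Reine Angew. Math. 362 (1985).

[HLW] H. Hong, H. Li, G. Wang, *The stable Bernstein theorem in $\mathbb R^7$*, arXiv:2609.15720.

[La] H. B. Lawson, Jr., *The equivariant Plateau problem and interior regularity*, Trans. Amer. Math. Soc. 173 (1972).

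[Li] F.-H. Lin, *Minimality and stability of minimal hypersurfaces*, Bull. Austral. Math. Soc. 36 (1987).

[Ma] L. Mazet, *Stable minimal hypersurfaces in $\mathbb R^6$*, arXiv:2405.14676.

[MR] W. H. Meeks III, H. Rosenberg, *The uniqueness of the helicoid*, Ann. of Math. 161 (2005).

[Na] N. Nadirashvili, *Hadamard's and Calabi–Yau's conjectures on negatively curved and minimal surfaces*, Invent. Math. 126 (1996).

[Po] A. V. Pogorelov, *On the stability of minimal surfaces*, Dokl. Akad. Nauk SSSR 260 (1981).

[Ro] H. Rosenberg, *Intersection of minimal surfaces of bounded curvature*, Bull. Sci. Math. 125 (2001).

[Sc] R. Schoen, *Estimates for stable minimal surfaces in three-dimensional manifolds*, Ann. of Math. Stud. 103, 1983.

[Si] L. Simon, *Lectures on geometric measure theory*, Australian National University, 1983.

[TTV] S. Terracini, G. Tortone, S. Vita, *Higher order boundary Harnack principle via degenerate equations*, Arch. Ration. Mech. Anal. 248 (2024).

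[Wh] H. Whitney, *Differentiable even functions*, Duke Math. J. 10 (1943).

[Ya] S.-T. Yau, *Review of geometry and analysis*, in Mathematics: Frontiers and Perspectives, Amer. Math. Soc., 2000.
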